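\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.8cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LF}{\mathcal{F}}
\newcommand{\LG}{\mathcal{G}}
\newcommand{\LH}{\mathcal{H}}
\newcommand{\LY}{\mathcal{Y}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
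\DeclareMathOperator{\osc}{osc}

\title{\bfseries On the reconstruction of $\SLE(3)$ and $\CLE(3)$\\ from the Ising magnetization field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in the scaling limit of the critical planar Ising model, the magnetization field determines the spin interfaces: the nested $\CLE_3$ and the chordal $\SLE_3$ are measurable functions of the field. We also prove that the magnetization field is a Markov random field. The FK-Ising clusters behave differently. They are not determined by the field, but once the field is given they are independent in disjoint regions.

The proof observes the spins through a weak Gaussian noise and compares two independent samples of the conditional law. It uses three ingredients:
\begin{itemize}
\item[a)] the cluster-swapping symmetry of two Ising models in a common external field;
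\item[b)] the RSW estimates, which make every monochromatic path tortuous;
\item[c)] the fact that the four-arm exponent of the spin model is larger than $2$.
\end{itemize}
A separate argument shows that conditional expectations given the noisy spins pass to the scaling limit.
\end{abstract}

\section{Introduction}

The Ising model on a finite set $\Omega_\delta\subset\delta\Z^2$, with prescribed spins outside of $\Omega_\delta$, is the probability measure on $\{\pm1\}^{\Omega_\delta}$ given by
\[
\mu[\sigma]\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big).
\]
We always take the critical value $\beta=\frac12\log(1+\sqrt2)$. Given $\sigma$, open each edge whose endpoints carry the same spin independently with probability $p=1-e^{-2\beta}$. The resulting bond configuration $\omega$ is critical FK-Ising percolation.

The scaling limit of this model has two descriptions. The first one is by random curves. With Dobrushin boundary condition, the spin interface $\gamma^\delta$ converges to $\SLE_3$ and the FK interface converges to $\SLE_{16/3}$ \cite{CDHKS}. In a wired domain, the FK exploration path converges to $\SLE_{16/3}(16/3-6)$ \cite{KS,GW}. With plus boundary condition, the collection $\Gamma^\delta$ of spin interfaces converges to the nested $\CLE_3$ \cite{BH}. The second description is by a random distribution: the \emph{magnetization field}
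\[
\Phi^\delta(g)=\delta^{15/8}\sum_x g(x)\sigma_x
\]
converges to a conformally covariant field $\Phi$ \cite{CGN}, whose moments are the spin correlations of conformal field theory \cite{CHI}.

Do the two descriptions carry the same information? One direction is known: $\Phi$ can be built from the FK loops and independent signs \cite{CCK}, from a Gaussian free field and independent signs \cite{AHL}, and from the spin interfaces \cite{CS}. This article is about the other direction. The difficulty is that $\Phi$ records only averages. For instance, setting all the spins along a segment to $+1$ rearranges the macroscopic interfaces and has no effect on the limit of $\Phi^\delta$.

For an open set $U$, let $\LF(U)$ be the $\sigma$-algebra generated by $\Phi(g)$, $g\in C_c^\infty(U)$. All $\sigma$-algebras are completed.

\begin{theorem}\label{thm::interfaces}
Let $\Omega$ be a Jordan domain and let $\Omega_\delta$ be discrete approximations of $\Omega$ as in \cite{BH}.
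\begin{enumerate}
\item[(1)] With plus boundary condition, let $(\Phi,\Gamma)$ be any subsequential limit in law of $(\Phi^\delta,\Gamma^\delta)$. Then the nested $\CLE_3$ $\Gamma$ is a measurable function of $\Phi$. This function is local: for every open $U\subset\Omega$, the collection of loops of $\Gamma$ contained in $U$ is $\LF(U)$-measurable.
\item[(2)] With Dobrushin boundary condition, let $(\Phi,\gamma)$ be any subsequential limit in law of $(\Phi^\delta,\gamma^\delta)$. Then the $\SLE_3$ curve $\gamma$ is a measurable function of $\Phi$.
\end{enumerate}
\end{theorem}

Together with \cite{CS}, which we do not use, item (1) says that the field and the loops generate the same $\sigma$-algebra. Theorem~\ref{thm::interfaces} is the Ising counterpart of the fact that the Gaussian free field determines its $\SLE_4$ level lines \cite{SS,Dub}. Our proof is unrelated to the proofs given there.

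Our second question concerns the Markov property. On the lattice, the spins along a circuit make its inside independent of its outside. As stressed by Garban and Wu \cite{GW}, such a property need not survive a scaling limit, because convergence in law does not imply convergence of conditional laws. For exploration paths they overcome this by using the convergence of the model in the unexplored domain. For the field there is a further obstacle: the two sides could communicate through microscopic features of the circuit which $\Phi$ does not see. We show that they do not. For $A\subset\Omega$, let $\LG(A)$ be the intersection of the $\LF(N)$ over all open $N$ with $A\subset N\subset\Omega$.

\begin{theorem}\label{thm::markov}
Let $\Phi$ be the magnetization field in a Jordan domain $\Omega$ with plus boundary condition, or in the plane $\Omega=\C$. Let $U\subset\Omega$ be open, and take closures and boundaries relative to $\Omega$. For every open $N$ with $\partial U\subset N\subset\Omega$, the $\sigma$-algebras $\LF(U)$ and $\LF(\Omega\setminus\overline U)$ are conditionally independent given $\LF(N)$. Moreover, $\LG(\overline U)$ and $\LG(\Omega\setminus U)$ are conditionally independent given $\LG(\partial U)$.
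\end{theorem}

Thus $\Phi$ has the Markov property of Euclidean field theory \cite{Nel}, in its germ form, for all open sets including half-planes. To our knowledge, neither theorem was known. In Section~\ref{sec::fk} we show that the FK clusters are \emph{not} a function of $\Phi$, and that given $\Phi$ they are independent in disjoint regions.

\smallskip
Our strategy is as follows. Fix a scale $\eps$ with $\delta\ll\eps\ll1$.
\begin{enumerate}
\item We observe the spins through an additive Gaussian noise, tuned so that a block of size $\eps$ yields an amount of information of order one. Given the observation $Y$, the spins form an Ising model in an external field. The observation is microscopic, but we prove in Section~\ref{sec::conditional} that it can be replaced by a noisy function of $\Phi$.
\item We sample a second configuration $\sigma'$ from the conditional law given $Y$. The set $\{\sigma\ne\sigma'\}$ splits into \emph{disagreement clusters} with independent fair signs, see Section~\ref{subsec::replicas}.
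\item We show that these clusters are small, see Section~\ref{subsec::small}. On the one hand, $Y$ determines the total magnetization up to an error $\eps^{7/8}$, so that large clusters have total mass $O(\eps^{7/8})$. On the other hand, a large cluster collects a mass of order $\eps^{15/8}$ in a positive fraction of the blocks along its side, and tortuosity makes the number of these blocks much larger than $\eps^{-1}$. Theorem~\ref{thm::markov} follows from this step.
\item Flipping a small cluster changes the macroscopic interfaces significantly only at a four-arm point. As the four-arm exponent is $21/8>2$, the Efron--Stein inequality for the signs of the clusters gives Theorem~\ref{thm::interfaces}.
\end{enumerate}

Several of these tools come from the study of the random field Ising model. The cluster representation for two copies goes back to \cite{CMR,She}. Playing a fluctuation bound of Aizenman--Wehr type \cite{AW} against the tortuosity \cite{AB} of disagreement paths is the idea behind the exponential decay proved in \cite{DX,AHP}. There the field is independent of the spins. Here it is generated by the spins, as in the information-theoretic form of stochastic localization \cite{EM}. Consequently each of the two copies is \emph{exactly} a critical Ising model, and we only need estimates for that model. The scaling of the noise is the one of \cite{CSZ}.

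\section{Preliminaries}

Unless stated otherwise, $\mu$ is the critical Ising measure on a finite set $\Omega_\delta$ with arbitrary boundary spins, and every compact subset of $\Omega$ is covered by $\Omega_\delta$ for small $\delta$. For $\Omega=\C$ we take boxes growing to the whole plane, with plus boundary condition. The infinite-volume measure is denoted by $\mu_\infty$. Paths, circuits and clusters are nearest-neighbour ones, and $*$-paths may also use diagonals. Constants may depend on fixed compact sets and lengths, but not on $\delta$ or on the boundary spins.

\subsection{Estimates for the critical model}

Besides the FKG inequality and the monotonicity in the boundary condition, we use the following known facts.

\begin{enumerate}
\item[(I1)] \emph{RSW} \cite{DHN,CDH}. There is $c_0>0$ such that, for $r\ge100\delta$ and whatever the spins outside of the annulus $B(z,2r)\setminus B(z,r)$, this annulus contains a plus circuit around its hole with probability at least $c_0$. The same holds for minus circuits, and for open circuits under the infinite-volume FK-Ising measure $\phi$.
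\item[(I2)] \emph{One arm} \cite{DHN}. Both $\phi[x\leftrightarrow\partial B(x,r)]$ and the mean of $\sigma_x$ in $B(x,r)$ with plus boundary condition are comparable to $(\delta/r)^{1/8}$.
\item[(I3)] \emph{Correlations} \cite{CHI,New}. The function $G(x,y)=\mu_\infty[\sigma_x\sigma_y]$ is equivalent to $\mathfrak c\,(\delta/|x-y|)^{1/4}$ as $|x-y|/\delta\to\infty$, for a constant $\mathfrak c>0$. Odd correlations vanish, and $0\le\mu_\infty[\sigma_{x_1}\cdots\sigma_{x_{2k}}]\le\sum_{\text{pairings}}\prod G(x_i,x_j)$.
\item[(I4)] \emph{Four arms} \cite{Wu1,KL}. Under $\mu_\infty$, the probability that $B(z,\rho)\setminus B(z,r)$ is crossed by two plus paths and two minus $*$-paths in alternating order is $(r/\rho)^{21/8+o(1)}$. We only use that it is at most $C(r/\rho)^{5/2}$ for $\delta\le r\le\rho$.
\end{enumerate}

The next lemma is standard.

\begin{lemma}\label{lem::mixing}
Whatever the spins outside of $B(z,2r)$, the law of the spins in $B(z,r)$ has a density in $[C^{-1},C]$ with respect to their law under $\mu_\infty$.
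\end{lemma}

\begin{proof}
We may assume $r\ge100\delta$. Let $\nu^\xi$ be the law in $B(z,r)$ for the boundary condition $\xi$. By monotonicity, the ratio $\nu^\xi/\nu^-$ is an increasing function of the configuration. It therefore lies between $\nu^+[\text{all }-]/\nu^-[\text{all }-]$ and $\nu^+[\text{all }+]/\nu^-[\text{all }+]$. Conditioning on the outermost plus circuit in the annulus gives $\nu^-[\text{all }+]\ge c_0\,\nu^+[\text{all }+]$, and symmetrically. So $\nu^\xi/\nu^-\in[c_0,c_0^{-1}]$. Finally, the law under $\mu_\infty$ is a mixture of the $\nu^\xi$.
\end{proof}

By Lemma~\ref{lem::mixing} and (I3), for $g$ supported in a fixed compact subset of $\Omega$, and for a square $b$ of side $\eps\ge\delta$ in this compact set,
\begin{equation}\label{eqn::second_moment}
\E[\Phi^\delta(g)^2]\le C\delta^2\sum_xg(x)^2,\qquad \E[\Phi^\delta(\one_b)^2]\le C\eps^{15/4}.
\end{equation}
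In particular $\Phi^\delta$ is tight, and any limit $\Phi$ extends by $L^2$-continuity to indicator functions of squares. The variables $\Phi^\delta(\one_b)$ converge jointly with $\Phi^\delta$, and $\Phi(\one_b)$ is $\LF(U)$-measurable when $\overline b\subset U$.

\subsection{Local functionals of the interfaces}

Interfaces are made of the dual edges which separate opposite spins. Where four such edges meet, we pair them so that the two plus sites are separated. Then each interface has a plus path along one side and a minus $*$-path along the other. An \emph{arc} is the trace of a piece of an interface, possibly of a whole loop.

Let $d_H$ be the Hausdorff distance. A pair $(K,d)$, where $K\subset\Q^2$ is finite and $d>0$ is rational, is \emph{admissible for $U$} if $\diam K\ge10d$ and the closed $5d$-neighbourhood of $K$ is contained in $U$. Set
\begin{equation}\label{eqn::functional}
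F_{K,d}(\sigma)=\min\Big(d,\ \inf_{\alpha\text{ arc}}d_H(\alpha,K)\Big).
\end{equation}
This depends only on the spins within distance $d+2\delta$ of $K$. For a set $B$, let $\osc_BF(\sigma)$ be the maximum of $|F(\sigma)-F(\tilde\sigma)|$ over all $\tilde\sigma$ which agree with $\sigma$ outside of $B$.

\begin{lemma}\label{lem::osc}
There is $c>0$ such that the following holds. Suppose $(K,d)$ is admissible for $\Omega$. For $\delta\le r\le d/100$ and $z$ within distance $2d$ of $K$,
\[
\E\big[(\osc_{B(z,3r)}F_{K,d})^2\big]\le Cr^{2+c}.
\]
\end{lemma}

\begin{proof}
Put $\rho_k=6r\,2^k$. A \emph{strand to $\rho$} is a piece of an interface which crosses $B(z,\rho)\setminus B(z,\rho_0)$ and meets the two circles only at its ends. Strands do not depend on the spins in $B(z,3r)$, and their number is even. Let $H$ be the event that there is a strand to $d$. For $k\ge1$ let $E_k$ be the event that there are at least four strands to $\rho_k$, and let $E_0$ be the sure event.

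Only arcs of diameter at least $8d$ matter in \eqref{eqn::functional}. Outside of $H$ they avoid $B(z,\rho_0)$, so the oscillation is zero. Suppose next that $\rho_k\le d$ and that there are exactly two strands to $\rho_k$. Whatever the spins in $B(z,3r)$, the inner ends of these strands are joined by a piece of interface which stays in $B(z,\rho_k)$. Changing these spins thus replaces one such piece by another. Given an arc $\alpha$ of diameter at least $8d$, substitute the new piece for the old one if $\alpha$ contains it entirely, and otherwise delete from $\alpha$ the part of the old piece that it contains. We obtain an arc of the new configuration within Hausdorff distance $2\rho_k$ of $\alpha$. So the oscillation is at most $2\rho_k$. It is also at most $d$ in all cases. Considering the largest $k$ for which $\rho_k\le d$ and $E_k$ holds, we get
\[
\E\big[(\osc_{B(z,3r)}F_{K,d})^2\big]\le16\sum_{k:\rho_k\le d}\rho_k^2\,\PP[E_k\cap H].
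\]
The event $E_k$ implies four alternating arms, and $H$ excludes a minus circuit in $B(z,d)\setminus B(z,3\rho_k)$. By (I1), (I4) and Lemma~\ref{lem::mixing}, there is $c\in(0,1/2)$ with $\PP[E_k\cap H]\le C(r/\rho_k)^{5/2}\rho_k^c$. Summing over $k$ gives the claim.
\end{proof}

\subsection{Magnetization near a plus path}

\begin{lemma}\label{lem::near_path}
There are an integer $L\ge12$ and $c_1>0$ such that the following holds for $\delta\le\eps/100$. Let $x$ be a site and let $\gamma$ be a path from $B(x,3\eps)$ to the complement of $B(x,L\eps)$. Let $\nu$ be the critical Ising measure in $B(x,L\eps)$ with any boundary condition, conditioned to be plus on $\gamma\cap B(x,L\eps)$. Then $\nu[\sigma_x]\ge c_1(\delta/\eps)^{1/8}$.
\end{lemma}

\begin{proof}
Let $E$ be the event that there is a plus circuit around $x$ in $B(x,L\eps)\setminus B(x,6\eps)$. By FKG and (I1), $\nu[E]\ge1-\theta(L)$, where $\theta(L)\to0$ as $L\to\infty$.

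On $E$, condition on the outermost such circuit. The mean of $\sigma_x$ is then the probability, under a wired FK measure, that $x$ is connected to this circuit or to $\gamma$. This is at least the $\phi$-probability that $x\leftrightarrow\partial B(x,6\eps)$ and that $B(x,6\eps)\setminus B(x,3\eps)$ contains an open circuit around $x$. By FKG, (I1) and (I2), it is at least $c(\delta/\eps)^{1/8}$.

Outside of $E$, condition on the spins outside of $B(x,6\eps)$. By monotonicity and (I2), the mean of $\sigma_x$ is at least $-C(\delta/\eps)^{1/8}$. The constants $c$ and $C$ do not depend on $L$, so it suffices to take $L$ large.
\end{proof}

\subsection{Tortuosity}

The following lemma is a variant of the roughness theorem of \cite{AB}. We need it for curves which only stay close to a plus path, so we give a proof.

\begin{lemma}\label{lem::tortuosity}
Let $R'\subset\Omega$ be a closed rectangle of height $h$ with sides parallel to the axes, and let $A\ge h$. Let $\mathcal S_{A,\eps}$ be the event that there exist a plus path $\gamma$ of diameter at least $h$, and a curve $\Pi\subset R'$ of length at most $A$ from the bottom to the top of $R'$, such that every point of $\Pi$ is within distance $4\eps$ of $\gamma$. Then
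\[
\lim_{\eps\to0}\limsup_{\delta\to0}\PP[\mathcal S_{A,\eps}]=0.
\]
\end{lemma}

\begin{proof}
Assume that the heights range over $[0,h]$. Let $M$ be a large integer, and put $a=4A/h$ and $r_k=hM^{-k}$. Choose $n$ with $a(1+a)/\sqrt n\le1/(100M)$, and then $\eps\le r_{n+1}/400$.

Suppose $\mathcal S_{A,\eps}$ holds. Let $p(y)$ be the first point of $\Pi$ at height $y$, and let $\Lambda_k$ be the length of the polygon with vertices $p(jr_k)$, $0\le j\le M^k$. The sequence $\Lambda_k$ is nondecreasing and bounded by $A$. Hence $\Lambda_{k+1}-\Lambda_k\le A/n$ for some $k\in\{1,\dots,n\}$.

Put $m=M^k$. At most $m/4$ sides of the $k$th polygon are longer than $ar_k$, and at most $m/4$ gain more than $ar_k/n$ in length in the next refinement. Call the remaining sides \emph{straight}. The new vertices attached to a straight side lie in an ellipse whose foci are the ends of this side, and are therefore within distance $ar_k/\sqrt n$ of it. The length of the side is at most $a$ times its height. So each new vertex is within distance $(1+a)ar_k/\sqrt n\le r_{k+1}/100$ of the point of the side at the same height.

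Round the abscissae of the vertices of the $k$th polygon to multiples of $r_{k+1}/100$. On each rounded straight side, mark the $M$ points whose heights are multiples of $r_{k+1}$, the top end excepted. We get at least $Mm/2$ points at distinct heights, each within distance $3r_{k+1}/100$ of $\gamma$. None of them is surrounded by a minus circuit in the annulus of radii $r_{k+1}/10$ and $r_{k+1}/5$. These annuli are disjoint. By (I1), for a given set of marked points this has probability at most $(1-c_0)^{Mm/2}$.

It remains to count the sets of marked points. In units of $r_{k+1}/100$, the rounded abscissae form a sequence of integers with $m$ steps and total variation at most $V=m(100AM/h+1)$. There are at most $CMm$ starting points, $2^m\binom{V+m}{m}$ sequences of steps, and $2^m$ choices of the straight sides. This makes at most $(CM)^{2m}$ possibilities, where $C$ does not depend on $M$ or $k$. Hence
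\[
\limsup_{\delta\to0}\PP[\mathcal S_{A,\eps}]\le\sum_{k\ge1}\Big((CM)^2(1-c_0)^{M/2}\Big)^{M^k},
\]
and the right-hand side tends to zero as $M\to\infty$.
\end{proof}

\subsection{Two copies in a common field}\label{subsec::replicas}

Let $\sigma$ and $\sigma'$ be independent samples of the measure proportional to $\mu[\sigma]\exp(\sum_xu_x\sigma_x)$, where the $u_x$ are arbitrary real numbers. Set
\[
S=(\sigma+\sigma')/2,\qquad D=(\sigma-\sigma')/2.
\]
Given $(\sigma,\sigma')$, put a \emph{bond} on each edge $xy$ with $D_x=D_y\ne0$ independently with probability $1-e^{-4\beta}$. The \emph{disagreement clusters} are the components of $\{D\ne0\}$ for these bonds. The value of $D$ on a cluster is its \emph{sign}, and $\sigma$ is equal to this sign on the cluster.

\begin{lemma}[\cite{CMR,She}]\label{lem::swap}
Given $S$ and the bonds, the signs of the disagreement clusters are independent and uniform.
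\end{lemma}

\begin{proof}
The weight of $(\sigma,\sigma')$ is $\exp\big(2\beta\sum_{x\sim y}(S_xS_y+D_xD_y)+2\sum_xu_xS_x\big)$, and $D=0$ on the boundary. Given $S$, the field $D$ is thus an Ising model on $\{S=0\}$ at inverse temperature $2\beta$, with free boundary condition and no external field. The bonds are its Edwards--Sokal bonds.
\end{proof}

\section{Convergence of conditional expectations}\label{sec::conditional}

In this section we fix $t>0$ and a finite union $O$ of half-open dyadic squares with $\overline O\subset\Omega$. The \emph{observation} is
\begin{equation}\label{eqn::observation}
Y_x=\lambda\sigma_x+\xi_x,\quad x\in O\cap\delta\Z^2,\qquad\text{where }\lambda=\sqrt t\,\delta^{7/8},
\end{equation}
and the $\xi_x$ are standard Gaussian variables, independent of everything else. Since $\sigma_x^2=1$, the conditional law of $\sigma$ given $Y$ is of the form considered in Section~\ref{subsec::replicas}, with $u=\lambda Y$ on $O$ and $u=0$ elsewhere. This is the reason for observing single spins. A noisy observation of block sums would add an antiferromagnetic interaction.

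We now return to block sums. Cut $O$ into squares $b$ of small dyadic side $\eta$, and let $n_b$ be the number of sites in $b$. The \emph{coarse observation} $Y^\eta$ is the vector with coordinates
\[
n_b^{-1/2}\sum_{x\in b}Y_x=a_b^\delta\,\Phi^\delta(\one_b)+\xi_b.
\]
Here the $\xi_b$ are independent standard Gaussian variables and $a_b^\delta\to\sqrt t/\eta$ as $\delta\to0$. Its continuous analogue is $\LY^\eta=(\sqrt t\,\eta^{-1}\Phi(\one_b)+\xi_b)_b$.

\begin{proposition}\label{prop::conditional}
Let $X^\delta$ be random vectors of norm at most $1$, with $(X^\delta,\sigma)$ independent of the noise. Suppose $(X^\delta,\Phi^\delta)\to(X,\Phi)$ in law. Then
\begin{enumerate}
\item[(1)] $\displaystyle\lim_{\eta\to0}\limsup_{\delta\to0}\E\big|\E[X^\delta\mid Y]-\E[X^\delta\mid Y^\eta]\big|=0$;
\item[(2)] for fixed $\eta$, $\E[X^\delta\mid Y^\eta]$ converges in law to $\E[X\mid\LY^\eta]$.
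\end{enumerate}
\end{proposition}

Let $\tilde\sigma$ be an independent sample of $\mu$. Let $\langle\cdot,\cdot\rangle$ be the scalar product on $\R^{O\cap\delta\Z^2}$, and let $P$ be the orthogonal projection on the functions which are constant on each $b$. Set
\[
Q=\lambda^2\langle\sigma,\tilde\sigma\rangle,\qquad Q^\eta=\lambda^2\langle P\sigma,P\tilde\sigma\rangle.
\]

\begin{lemma}\label{lem::overlap}
For every $t>0$ we have $\limsup_{\delta\to0}\E[e^Q]<\infty$ and $\lim_{\eta\to0}\limsup_{\delta\to0}\E[(Q-Q^\eta)^2]=0$.
\end{lemma}

\begin{proof}
Cut $O$ into squares $O_j$ of small dyadic side $r$, and write $Q=\sum_jQ_j$ accordingly. Let $G_j$ be the restriction of $G$ to $O_j\times O_j$. By (I3), its Hilbert--Schmidt norm satisfies $\lambda^2\|G_j\|\le Ctr^{7/4}$. By (I3) again, under $\mu_\infty\otimes\mu_\infty$ the odd moments of $Q_j$ vanish and
\[
\E[Q_j^{2k}]=\lambda^{4k}\sum_{x_1,\dots,x_{2k}\in O_j}\mu_\infty[\sigma_{x_1}\cdots\sigma_{x_{2k}}]^2\le\big((2k-1)!!\big)^2(\lambda^2\|G_j\|)^{2k}\le(2k)!\,(Ctr^{7/4})^{2k}.
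\]
Fix $r$ so small that this gives $\E[e^{25Q_j}]\le2$. Split the squares into $25$ classes according to their position modulo $5r$. Within one class, Lemma~\ref{lem::mixing} and successive conditioning bound $\E[\prod_je^{25Q_j}]$ under $\mu\otimes\mu$ by a constant. H\"older's inequality gives the first claim.

For the second claim, by the triangle inequality and Lemma~\ref{lem::mixing}, it suffices to treat one square $O_j$ under $\mu_\infty\otimes\mu_\infty$. There
\[
\lambda^4\,\E\big[\langle(1-P)\sigma,\tilde\sigma\rangle^2\big]=\lambda^4\,\mathrm{Tr}\big[((1-P)G_j)^2\big]\le\lambda^4\|(1-P)G_j\|^2.
\]
By (I3), $\delta^{-1/4}G_j$ converges in $L^2(O_j\times O_j)$ to $k(x,y)=\mathfrak c|x-y|^{-1/4}$. The right-hand side therefore converges to $t^2\|k-k_\eta\|_{L^2}^2$, where $k_\eta$ is obtained by averaging $k$ over $\eta$-squares in the first variable. This tends to zero with $\eta$.
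\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::conditional}]
For (1) we may assume that $X=X^\delta$ is real-valued. Let $\E_0$ be the expectation under which $y$ is a standard Gaussian vector, and define
\[
Z_X(y)=\E\big[Xe^{\lambda\langle\sigma,y\rangle-\lambda^2|\sigma|^2/2}\big],\qquad
Z_X^\eta(y)=\E_0[Z_X\mid Py]=\E\big[Xe^{\lambda\langle P\sigma,y\rangle-\lambda^2|P\sigma|^2/2}\big].
\]
The observation $Y$ has density $Z_1$ with respect to the standard Gaussian law. Moreover $\E[X\mid Y]=(Z_X/Z_1)(Y)$ and $\E[X\mid Y^\eta]=(Z_X^\eta/Z_1^\eta)(Y)$. As $|Z_X^\eta|\le Z_1^\eta$,
\[
\E\big|\E[X\mid Y]-\E[X\mid Y^\eta]\big|=\E_0\Big|Z_X-Z_1\frac{Z_X^\eta}{Z_1^\eta}\Big|\le\E_0|Z_X-Z_X^\eta|+\E_0|Z_1-Z_1^\eta|.
\]
Let $(\tilde X,\tilde\sigma)$ be an independent copy of $(X,\sigma)$. Gaussian integration gives $\E_0[Z_X^2]=\E[X\tilde Xe^Q]$ and $\E_0[(Z_X^\eta)^2]=\E[X\tilde Xe^{Q^\eta}]$. By orthogonality,
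\[
\E_0[(Z_X-Z_X^\eta)^2]=\E[X\tilde X(e^Q-e^{Q^\eta})]\le\|Q-Q^\eta\|_2\,\big(\|e^Q\|_2+\|e^{Q^\eta}\|_2\big).
\]
The same identities with $X=1$ and $2t$ in place of $t$ show that $\E[e^{2Q^\eta}]\le\E[e^{2Q}]$. Item (1) now follows from Lemma~\ref{lem::overlap}.

For (2), let $\varphi$ be the standard Gaussian density and put $m^\delta=(a_b^\delta\Phi^\delta(\one_b))_b$. Then
\[
\E[X^\delta\mid Y^\eta=y]=\frac{\E[X^\delta\varphi(y-m^\delta)]}{\E[\varphi(y-m^\delta)]}.
\]
The numerator and the denominator are uniformly Lipschitz in $y$. They converge to the corresponding expressions for $(X,\Phi)$, and the limiting denominator is positive. So the ratio converges locally uniformly. Since $Y^\eta\to\LY^\eta$ in law, this proves (2).
\end{proof}

\section{Proof of Theorems~\ref{thm::interfaces} and~\ref{thm::markov}}

\subsection{General setup}

Let $L$ be the constant of Lemma~\ref{lem::near_path} and fix a power of two $J>36(2L+5)^2$. For a small dyadic $\eps$, a \emph{block} is a half-open square of the grid $\eps\Z^2$, and a \emph{cell} is a half-open square of the grid $J\eps\Z^2$. A \emph{window} is a finite union $W$ of half-open dyadic squares with $\overline W\subset\Omega$. We take $\eps$ so small that $W$ is a union of cells.

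\begin{definition}\label{def::observation}
In each cell of $W$, choose one of the $J^2$ blocks uniformly, independently of everything else. Let $O$ be the union of the chosen blocks. The $(W,\eps)$-observation $Y$ consists of $O$ and of the variables \eqref{eqn::observation} with $t=\eps^{-7/4}$.
\end{definition}

The random choice has two purposes. It provides unbiased estimates of the magnetization, and it leaves most of the space free of external field. We also include $O$ in $Y^\eta$ and $\LY^\eta$. For fixed $\eps$ it takes finitely many values, so Proposition~\ref{prop::conditional} still applies.

\begin{lemma}\label{lem::estimator}
Let $g$ be constant on cells, supported in $W$ and bounded by $1$. Set
\[
\widehat\Phi^\delta(g)=J^2\delta^{15/8}\lambda^{-1}\sum_{x\in O}g(x)Y_x.
\]
For $\delta\le\eps$ we have $\E[(\Phi^\delta(g)-\widehat\Phi^\delta(g))^2]\le C\eps^{7/4}$, where $C$ depends only on a compact subset of $\Omega$ containing the support of $g$.
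\end{lemma}

\begin{proof}
Given $\sigma$, the contributions of the cells to $\widehat\Phi^\delta(g)$ are independent, and their means add up to $\Phi^\delta(g)$. By \eqref{eqn::second_moment}, each has second moment at most $C(\eps^{15/4}+\delta^{15/4}\lambda^{-2}(\eps/\delta)^2)\le C\eps^{15/4}$. At most $C\eps^{-2}$ cells contribute.
\end{proof}

Given $Y$, let $\sigma'$ be an independent sample of the conditional law of $\sigma$, and sample the bonds as in Section~\ref{subsec::replicas}. Let $\LH$ be the $\sigma$-algebra generated by $Y$, $S$ and the bonds. We will use two facts repeatedly: the signs of the disagreement clusters are independent and uniform given $\LH$, and the unconditional law of $\sigma$ is $\mu$.

\subsection{The disagreement clusters are small}\label{subsec::small}

\begin{proposition}\label{prop::small}
Let $W$ be a window, let $K$ be a compact subset of its interior, and let $\ell>0$. Then
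\[
\lim_{\eps\to0}\limsup_{\delta\to0}\PP[\text{a disagreement cluster of diameter at least $\ell$ meets }K]=0.
\]
\end{proposition}

We first bound the mass of the large clusters from above. For $h>0$, call a disagreement cluster \emph{large} if its diameter is at least $h/2$. Let $\mathfrak m$ be $\delta^{15/8}$ times the number of sites of $W$ which belong to large clusters.

\begin{lemma}\label{lem::mass}
For fixed $W$ and $h$, we have $\limsup_{\delta\to0}\E[\mathfrak m]\le C\eps^{7/8}$, with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
Summing over all disagreement clusters $\mathcal C$, Lemmas~\ref{lem::swap} and~\ref{lem::estimator} give
\[
\delta^{15/4}\,\E\Big[\sum_{\mathcal C}|\mathcal C\cap W|^2\Big]=\delta^{15/4}\,\E\Big[\Big(\sum_{x\in W}D_x\Big)^2\Big]=\frac12\,\E\big[\Var(\Phi^\delta(\one_W)\mid Y)\big]\le C\eps^{7/4}.
\]
By the Cauchy--Schwarz inequality, it remains to show that the number of large clusters meeting $W$ has bounded expectation. Cover $W$ by finitely many balls $B(z,s)$ with $s\le h/20$ and $B(z,3s)\subset\Omega$. It suffices to bound the expectation of the number $n$ of disagreement clusters which cross one annulus $B(z,2s)\setminus B(z,s)$.

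Let $n^+$ be the number of plus clusters of the restriction of $\sigma$ to this annulus which cross it. Reveal these clusters one at a time, together with their minus boundaries. At each stage, the law of the unrevealed spins of the annulus is dominated by the law with plus spins outside of the annulus. By (I1), the conditional probability to find one more crossing cluster is at most $1-c_0$. Hence $\E[n^+]\le1/c_0$.

Now choose one crossing path in each of the $n$ disagreement clusters, in an $\LH$-measurable way. These paths are disjoint, hence cyclically ordered, and $\sigma$ is constant on each of them. If their signs change $2j$ times around the annulus, then $n^+\ge j$. When $n\ge2$, Lemma~\ref{lem::swap} gives $\E[j\mid\LH]=n/4$. Thus $\E[n]\le1+4/c_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop::small}]
Fix a dyadic $h\le\ell/20$ such that the $20h$-neighbourhood of $K$ is contained in $W$. A cluster as in the statement joins $z+[-h,h]^2$ to the complement of $z+[-4h,4h]^2$, for one of finitely many points $z\in h\Z^2$ within distance $2h$ of $K$. It then contains a path of bonds which crosses one of four $8h\times3h$ rectangles in the short direction. All these rectangles are treated in the same way, and the two signs play symmetric roles. So we choose coordinates in which the rectangle is $R=[0,8h]\times[0,3h]$, and we consider the event $\mathcal A$ that a path of bonds with $D=+1$ joins the bottom row of $R$ to its top row inside $R$. We must show that $\lim_{\eps}\limsup_\delta\PP[\mathcal A]=0$.

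On $\mathcal A$, let $\gamma$ be the leftmost such path. It is a plus path for $\sigma$ and a minus path for $\sigma'$. It cuts the horizontal strip containing $R$ into a left part and a right part. For a deterministic path $\gamma_0$, the event $\{\gamma=\gamma_0\}$ depends only on the spins and bonds of $R$ which lie on $\gamma_0$ or to its left. Assume $L\eps<h/4$ and $\delta\le\eps/100$.

\smallskip\noindent\emph{Step 1: a chain of blocks to the right of $\gamma$.}
Let $R'=[-h,9h]\times[h,2h]$. Let $\mathcal B$ be the set of blocks of $R'$ whose closure lies strictly to the right of $\gamma$, and which share a side with a block whose closure meets $\gamma$. Every nearest-neighbour path of blocks from the right side of $R'$ to its left side contains an element of $\mathcal B$, namely the block preceding the first one whose closure meets $\gamma$. By planar duality, $\mathcal B$ contains a self-avoiding $*$-path of blocks from the bottom of $R'$ to its top. Choose one as a function of $\gamma$, and let $m(\gamma)$ be its number of blocks.

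Joining the centres of these blocks, and extending vertically at both ends, gives a curve of length at most $2\eps\,m(\gamma)$. It crosses $R'$ from bottom to top and stays within distance $4\eps$ of $\gamma$. By Lemma~\ref{lem::tortuosity}, applied to $\sigma$, for every $A\ge h$,
\begin{equation}\label{eqn::short_chain}
\lim_{\eps\to0}\limsup_{\delta\to0}\PP[\mathcal A,\ m(\gamma)<A/\eps]=0.
\end{equation}

Call a block \emph{clear} if it is at distance more than $L\eps$ from $O$. Each block of $O$ prevents at most $(2L+5)^2$ blocks from being clear. The blocks of $O$ which can affect $J$ consecutive blocks of the chain lie in at most $36$ cells. By the choice of $J$, any $J$ consecutive blocks of the chain include a clear one. So the chain contains at least $\lfloor m(\gamma)/J\rfloor$ clear blocks.

\smallskip\noindent\emph{Step 2: each clear block carries mass.}
Condition on $Y$ and on $\gamma$. Let $x$ be a site in a clear block of the chain. Then $\gamma$ joins $B(x,3\eps)$ to the complement of $B(x,L\eps)$. Let $V$ be the component of $x$ in $(B(x,L\eps)\cap\delta\Z^2)\setminus\gamma$. It lies to the right of $\gamma$ and does not meet $O$. Condition further on both spin configurations outside of $V$, and on the bonds with no endpoint in $V$; these data determine the event we had conditioned on. Then $\sigma$ and $\sigma'$ are critical Ising models in $V$ with no external field, and their boundary values on $\gamma$ are plus and minus respectively. Lemma~\ref{lem::near_path}, applied to $\sigma$ and to $-\sigma'$, yields
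\[
\E[D_x\mid Y,\gamma]\ge c_1(\delta/\eps)^{1/8}.
\]

Suppose $x$ belongs to a disagreement cluster which is not large. This cluster does not meet $\gamma$, since it would otherwise contain $\gamma$. It is also too small to leave the strip. So it lies to the right of $\gamma$, and flipping its sign does not change $\gamma$. By Lemma~\ref{lem::swap}, this case contributes zero to $\E[D_x\mid Y,\gamma]$. Therefore
\[
\PP[x\text{ belongs to a large cluster}\mid Y,\gamma]\ge c_1(\delta/\eps)^{1/8}.
\]

\smallskip\noindent\emph{Step 3: conclusion.}
A block contains at least $(\eps/\delta)^2/2$ sites, and $R'\subset W$. Summing over the sites of the clear blocks of the chain, we obtain
\[
\E[\mathfrak m]\ge\frac{c_1}2\,\eps^{15/8}\Big\lfloor\frac A{J\eps}\Big\rfloor\,\PP[\mathcal A,\ m(\gamma)\ge A/\eps].
\]
By Lemma~\ref{lem::mass}, the last probability has $\limsup_\eps\limsup_\delta$ at most $C/A$, where $C$ does not depend on $A$. Combine this with \eqref{eqn::short_chain} and let $A\to\infty$.
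\end{proof}

\subsection{Reconstruction of the interfaces}

\begin{proposition}\label{prop::functional}
Let $U\subset\Omega$ be open and let $(K,d)$ be admissible for $U$. Write $F^\delta=F_{K,d}(\sigma)$. For arbitrary boundary spins, and for any subsequential limit $(F,\Phi)$ of $(F^\delta,\Phi^\delta)$, the variable $F$ is $\LF(U)$-measurable.
\end{proposition}

\begin{proof}
Let $K_1$ be the closed $(3d/2)$-neighbourhood of $K$. Choose a window $W$ whose interior contains $K_1$ and whose closure is contained in $U$. Given $Y$, the variables $F_{K,d}(\sigma)$ and $F_{K,d}(\sigma')$ are independent with the same law. Given $\LH$, they have the same mean, because flipping all the signs exchanges $\sigma$ and $\sigma'$. Hence
\[
\E[\Var(F^\delta\mid Y)]=\tfrac12\E\big[(F_{K,d}(\sigma)-F_{K,d}(\sigma'))^2\big]\le2\,\E[\Var(F^\delta\mid\LH)].
\]

Fix $\ell\le d/200$. Let $\mathcal E\in\LH$ be the event that every disagreement cluster meeting $K_1$ has diameter less than $\ell$. On $\mathcal E$, we sort these clusters into groups indexed by pairs $(r,z)$, where $r=2^k\delta\le2\ell$ with $k\ge0$, and $z\in r\Z^2$. A cluster belongs to the group $(r,z)$ if $r$ is the smallest of these scales which is at least its diameter, and if its first site in lexicographic order lies in $z+[0,r)^2$. For each $r$, only $O(r^{-2})$ deterministic points $z$ can occur, all within distance $2d$ of $K$.

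Given $\LH$, the sign vectors of the groups are independent, and they determine $F^\delta$. Resampling the signs of the group $(r,z)$ changes $\sigma$ only in $B(z,3r)$. The Efron--Stein inequality gives
\[
\one_{\mathcal E}\Var(F^\delta\mid\LH)\le\sum_{(r,z)}\E\big[(\osc_{B(z,3r)}F_{K,d}(\sigma))^2\,\big|\,\LH\big].
\]
After taking expectations, the right-hand side involves only the law $\mu$ of $\sigma$. By Lemma~\ref{lem::osc},
\[
\E[\Var(F^\delta\mid Y)]\le2d^2\,\PP[\mathcal E^c]+C\sum_{r}r^{-2}r^{2+c}\le2d^2\,\PP[\mathcal E^c]+C\ell^c.
\]
As $\ell$ is arbitrary, Proposition~\ref{prop::small} gives $\lim_\eps\limsup_\delta\E[\Var(F^\delta\mid Y)]=0$.

Now apply Proposition~\ref{prop::conditional} to a multiple of $(F^\delta,(F^\delta)^2)$. It shows that $\E[\Var(F\mid\LY^\eta)]$ can be made arbitrarily small by choosing first $\eps$ and then $\eta$ small. But $\LY^\eta$ is a function of $\LF(U)$-measurable variables and of independent randomness. So $\E[\Var(F\mid\LF(U))]\le\E[\Var(F\mid\LY^\eta)]$, and the left-hand side must vanish.
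\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::interfaces}]
(1) By \cite{BH}, the macroscopic loops of $\Gamma^\delta$ converge to those of $\Gamma$ in the uniform metric modulo reparametrization. The loops of $\Gamma$ are simple, disjoint from each other and from $\partial\Omega$, and only finitely many have diameter above any given threshold \cite{SW}. In particular $F_{K,d}(\sigma)$ converges, jointly with $(\Phi^\delta,\Gamma^\delta)$, to the quantity $F_{K,d}(\Gamma)$ defined by \eqref{eqn::functional} with the arcs of $\Gamma$. By Proposition~\ref{prop::functional}, $F_{K,d}(\Gamma)$ is $\LF(U)$-measurable whenever $(K,d)$ is admissible for $U$.

The arcs of $\Gamma$ form a closed family among the compact sets of positive diameter. Hence such a compact set $\alpha\subset U$ is an arc if and only if $F_{K,d}(\Gamma)\le d_H(\alpha,K)$ for all $(K,d)$ admissible for $U$. The loops contained in $U$ are the arcs which are Jordan curves. This countable family of Borel functionals therefore determines the collection of loops contained in $U$, and by the Lusin--Souslin theorem it does so measurably.

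(2) Let $a$ and $b$ be the marked boundary points. Let $s^\delta$ be the distance from $a$ to the union of the closed interfaces of diameter at least $|a-b|/2$, capped at $1$. Given $\gamma^\delta$, the boundary condition is plus on one side and minus on the other. If $s^\delta<s$, then on one of the two sides a $*$-path of the opposite sign joins $B(a,2s)$ to distance $|a-b|/5$ from $a$. By comparison with $\mu_\infty$ and (I1), this has probability at most $Cs^c$ for small $\delta$.

Pass to a further subsequence along which $s^\delta$ and all the $F_{K,d}(\sigma)$, with $(K,d)$ admissible for $\Omega$, converge jointly with $(\Phi^\delta,\gamma^\delta)$. The limit $s_0$ of $s^\delta$ is almost surely positive. The limits $F_{K,d}$ are functions of $\Phi$ by Proposition~\ref{prop::functional}.

The curve $\gamma$ is simple and meets $\partial\Omega$ only at $a$ and $b$. By approximating its pieces we see that, for each $n$, there is an admissible pair $(K,d)$ such that $d<1/n$, $F_{K,d}<d$, and $K$ meets both $B(a,1/n)$ and $B(b,1/n)$. Let $K_n$ come from the first such pair in a fixed enumeration; it is a function of $\Phi$. Suppose $3/n<\min(s_0,|a-b|/4)$. The lattice arcs which realize $F_{K,d}<d$ then cannot belong to closed interfaces, so they belong to $\gamma^\delta$. Hence $K_n$ is within Hausdorff distance $1/n$ of a piece of $\gamma$ which meets $B(a,3/n)$ and $B(b,3/n)$. As $\gamma$ is simple, $K_n$ converges to the trace of $\gamma$, and the trace determines $\gamma$.
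\end{proof}

\subsection{The Markov property}

We prove a statement which also covers the FK configuration $\omega$.

\begin{proposition}\label{prop::independence}
Let $\Omega$, $U$ and $N$ be as in Theorem~\ref{thm::markov}. Let $K\subset U$ and $K'\subset\Omega\setminus\overline U$ be compact. Let $X_1^\delta$ and $X_2^\delta$ be real functions, bounded by $1$, of the restrictions of $(\sigma,\omega)$ to $K$ and to $K'$ respectively. For any subsequential limit $(X_1,X_2,\Phi)$ of $(X_1^\delta,X_2^\delta,\Phi^\delta)$, we have $\Cov(X_1,X_2\mid\LF(N))=0$ almost surely.
\end{proposition}

\begin{proof}
Set $f_i(\sigma)=\E[X_i^\delta\mid\sigma]$. After slightly enlarging $K$ and $K'$, these functions depend only on the spins in $K$ and in $K'$. The edges of $\omega$ are independent given $\sigma$, so for any $(W,\eps)$-observation $Y$,
\[
\Cov(X_1^\delta,X_2^\delta\mid Y)=\tfrac12\E\big[(f_1(\sigma)-f_1(\sigma'))(f_2(\sigma)-f_2(\sigma'))\,\big|\,Y\big].
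\]
If no disagreement cluster meets both $K$ and $K'$, then flipping all the clusters which meet $K$ changes the sign of the first factor and preserves the second. By Lemma~\ref{lem::swap},
\begin{equation}\label{eqn::covariance}
\E\big|\Cov(X_1^\delta,X_2^\delta\mid Y)\big|\le2\,\PP[\text{a disagreement cluster meets $K$ and }K'].
\end{equation}

For each $n$ there is a compact $K_n\subset\Omega$ such that, for small $\delta$, the probability that a minus cluster of $\sigma$ meets $K$ and leaves $K_n$ is at most $1/n$. In the plane this follows from (I1). In a Jordan domain it holds because each minus cluster is surrounded by a loop, and the finitely many macroscopic loops of $\CLE_3$ avoid $\partial\Omega$. By Lemma~\ref{lem::swap}, the probability that a disagreement cluster meets $K$ and leaves $K_n$ is then at most $2/n$.

Choose windows $W_n$ which exhaust $N$, with $\overline{W_n}\subset N$ and with $\partial U\cap K_n$ in the interior of $W_n$. A cluster which meets $K$ and $K'$ and stays in $K_n$ has macroscopic diameter, and passes within distance $\delta$ of $\partial U\cap K_n$. By Proposition~\ref{prop::small}, we can choose $\eps_n\le1/n$ such that the $\limsup$ of \eqref{eqn::covariance} for the $(W_n,\eps_n)$-observation is at most $5/n$. Apply Proposition~\ref{prop::conditional} to a multiple of $(X_1^\delta,X_2^\delta,X_1^\delta X_2^\delta)$. For a small enough $\eta_n\le\eps_n$, the corresponding continuous observation $\LY_n$ satisfies
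\begin{equation}\label{eqn::covariance_limit}
\E\big|\Cov(X_1,X_2\mid\LY_n)\big|\le6/n.
\end{equation}

It remains to check that $\E[X\mid\LY_n]\to\E[X\mid\LF(N)]$ in $L^2$ for every bounded function $X$ of $(X_1,X_2,\Phi)$. Since $\LY_n$ is a function of $\LF(N)$-measurable variables and of independent randomness, we may assume that $X$ is $\LF(N)$-measurable. By density, we may assume that $X$ is a bounded continuous function of finitely many $\Phi(g)$ with $g\in C_c^\infty(N)$. The estimator of Lemma~\ref{lem::estimator} is a linear function of the coarse observation, and its error bound passes to the limit $\delta\to0$ by Fatou's lemma. Apply it to approximations of $g$ which are constant on cells, and use \eqref{eqn::second_moment}. We find that each $\Phi(g)$ is an $L^2$-limit of functions of $\LY_n$. The same is then true of $X$, which proves the convergence. Now let $n\to\infty$ in \eqref{eqn::covariance_limit}.
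\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm::markov}]
For the first claim, take $X_1^\delta$ and $X_2^\delta$ to be bounded continuous functions of finitely many $\Phi^\delta(g)$, with $g$ supported in $U$ and in $\Omega\setminus\overline U$ respectively, and apply Proposition~\ref{prop::independence}.

By a partition of unity, $\LG(\overline U)\subset\LF(U\cup N)=\LF(U)\vee\LF(N)$, and likewise $\LG(\Omega\setminus U)\subset\LF(\Omega\setminus\overline U)\vee\LF(N)$. So $\LG(\overline U)$ and $\LG(\Omega\setminus U)$ are conditionally independent given $\LF(N)$, for every neighbourhood $N$ of $\partial U$. As $N$ decreases along the directed family of these neighbourhoods, the orthogonal projections on $L^2(\LF(N))$ converge strongly to the projection on $L^2(\LG(\partial U))$. This gives the second claim.
\end{proof}

\section{The FK-Ising clusters given the field}\label{sec::fk}

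Proposition~\ref{prop::independence} with $N=\Omega$ shows that, in the scaling limit, FK observables supported in two disjoint compact sets are conditionally independent given $\Phi$. We now check that this is not because they are functions of $\Phi$. The FK four-arm exponent is $35/24$ \cite{Wu2}, which is smaller than $2$, and the resulting pivotal points carry randomness that the spins do not see. A related phenomenon in the continuum was established in \cite{MSW}.

\begin{proposition}
Let $R\subset\Omega$ be a closed square, and let $A^\delta$ be the event that $\omega$ crosses $R$ from left to right. There is $c>0$ such that, for all small $\delta$ and every function $f$ of the spins with values in $\{0,1\}$,
\[
\PP[f(\sigma)\ne\one_{A^\delta}]\ge c.
\]
In particular, no subsequential joint limit of $\one_{A^\delta}$ is a function of $\Phi$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the number of pivotal edges for $A^\delta$ in the central ninth of $R$, and let $\pi_4(r,\rho)$ be the alternating FK four-arm probability. We use the separation of arms and the quasi-multiplicativity proved in \cite{CDH}. One such edge is pivotal with probability comparable to $\pi_4(\delta,1)$. Two of them at distance $r$ are both pivotal with probability at most $C\pi_4(\delta,1)^2/\pi_4(r,1)$. Since $\pi_4(r,1)\ge cr^{3/2}$, we get $\E[\mathcal N^2]\le C\,\E[\mathcal N]^2$.

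Let $E=\{f(\sigma)\ne\one_{A^\delta}\}$. If an edge $e$ is open and pivotal, closing it keeps $\sigma$ admissible, multiplies the weight of $(\sigma,\omega)$ by $(1-p)/p$, and changes $\one_{A^\delta}$. Exactly one of the two configurations belongs to $E$. Together with finite energy, this gives $\PP[E,\ e\text{ pivotal}]\ge c\,\PP[e\text{ pivotal}]$. Summing over $e$ yields $\E[\mathcal N\one_E]\ge c\,\E[\mathcal N]$, and the Cauchy--Schwarz inequality gives the lower bound.

If the limit of $\one_{A^\delta}$ were a function of $\Phi$, it could be approximated in probability by continuous functions of finitely many $\Phi(g)$. Thresholding these functions would contradict the lower bound.
\end{proof}

We close with two questions which we do not settle. The first is whether $\LG(\partial U)$ in Theorem~\ref{thm::markov} can be replaced by the $\sigma$-algebra of the trace of $\Phi$ on a smooth boundary. Our mass estimate uses a two-dimensional window, and says nothing about observations along a curve.

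The second concerns other lattice models. The proof of Theorem~\ref{thm::interfaces} requires:
\begin{enumerate}
\item[(a)] a representation of the difference of two conditionally independent copies by clusters with independent signs;
\item[(b)] RSW estimates, with control of the one-arm probability and of the spin correlations;
\item[(c)] a four-arm exponent larger than $2$.
\end{enumerate}
Conformal invariance of the critical random-cluster model on $\Z^2$ has recently been obtained for all $q\in[1,4]$ \cite{OAI,ADHLM}, and the value of the exponent found in \cite{KL} for $q=3$ satisfies (c). It is therefore natural to expect that the three-state Potts field determines its $\CLE_{10/3}$ interfaces. What is missing is (a): for $q\ge3$, the interaction between the swapping variables is no longer ferromagnetic.

\end{document}
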